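\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{mathptmx}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PPA}{\ensuremath{\mathrm{PPA}}}
\newcommand{\PPAD}{\ensuremath{\mathrm{PPAD}}}
\newcommand{\FIXP}{\ensuremath{\mathrm{FIXP}}}
\newcommand{\BUA}{\ensuremath{\mathrm{BU}_a}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\floor}[1]{\left\lfloor#1\right\rfloor}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}

\begin{document}
\title{Consensus Halving without the Borsuk-Ulam Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
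\maketitle

\begin{abstract}
  By the Borsuk-Ulam theorem, any $n$ atomless measures on $[0,1]$ can
  be halved simultaneously with $n$ cuts. Finding the cuts is
  \PPA-complete, even if each side need only receive $41\%$ of every
  measure and $n+n^{0.99}$ cuts are allowed. We show that the
  Borsuk-Ulam theorem can be dispensed with once either the shares or
  the number of cuts is relaxed by a suitable constant factor.

  Our main result is a deterministic polynomial time algorithm that
  makes at most $n$ cuts and gives each side an absolute constant
  fraction of every measure. The best previous guarantee, due to Alon
  and Graur, was $1/(2n)$. Thus $\eps$-consensus halving is solvable
  in polynomial time for a constant $\eps<1$. Our second result is
  that with $2n$ cuts, \emph{exact} division of piecewise constant
  valuations in any prescribed ratio belongs to \PPAD. This problem,
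  which is total by a theorem of Stromquist and Woodall, was
  previously known to belong to \PPA.
\end{abstract}

\section{Introduction}
A topological proof that a problem has a solution seldom indicates how
to find one. The theory of total search problems explains this by
showing that the problem is computationally equivalent to the theorem
used in the proof. For discrete problems the Brouwer fixed point
theorem corresponds in this way to the class \PPAD, and the Borsuk-Ulam
theorem to the class $\PPA\supseteq\PPAD$~\cite{Pap94,ABB20}.

Once such an equivalence is known, one would like to know how far the
problem must be relaxed before the topology can be avoided. In this
paper we study this question for consensus halving, the first natural
problem shown to be \PPA-complete.

\subsection{Consensus Halving}
Let $\mu_1,\dots,\mu_n$ be atomless probability measures on $[0,1]$,
one for each of $n$ agents. We cut the interval at finitely many points
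and distribute the pieces between two sides $A^+$ and $A^-$. With $n$
cuts one can always achieve $\mu_i(A^+)=\mu_i(A^-)$ for
all~$i$~\cite{HR65,SS03}. If the measures live on disjoint intervals,
then $n$ cuts are needed just to give both sides a positive amount of
each. The discrete version of the problem is necklace
splitting~\cite{Alo87}.

A division is an \emph{$\eps$-consensus halving} if
$\abs{\mu_i(A^+)-\mu_i(A^-)}\le\eps$ for all $i$, that is, if each side
has a \emph{share} of at least $(1-\eps)/2$ of every measure.
Filos-Ratsikas and Goldberg~\cite{FG18,FG19} proved that computing one
with $n$ cuts is \PPA-complete for inverse polynomial $\eps$, when the
densities are explicit step functions. For valuations given by
algebraic circuits, Batziou, Hansen and H{\o}gh~\cite{BHH21} proved
that getting close to an exact solution is complete for the class
\BUA, and is thus equivalent to getting close to an exact Borsuk-Ulam
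point.

\subsection{Smaller Shares versus More Cuts}
The strongest known form of \PPA-hardness is due to Deligkas, Fearnley,
Hollender and Melissourgos~\cite{DFHM22}. It holds for every
$\eps<1/5$, hence for every share above $2/5$, even when $n+n^{1-c}$
cuts are allowed for a constant $c>0$.

The known upper bounds are far from this. With $n$ cuts, Alon and
Graur~\cite{AG20} obtain a share of $1/(2n)$ in polynomial time, and
they point out that their guarantee is not bounded away from zero. A
share of $1/4$ can be obtained when every measure is uniform on a
single interval~\cite{FHSZ20}. These results leave open that
$\eps$-consensus halving is \PPA-complete for \emph{every} constant
$\eps<1$.

Alternatively we may insist on accurate shares and allow more cuts.
Alon and Graur compute an $\eps$-consensus halving in polynomial time
with $n(2+\lceil\log_2(1/\eps)\rceil)$ cuts. By a theorem of Stromquist
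and Woodall~\cite{SW85}, for every $\alpha\in[0,1]$ there is a union
$A^+$ of at most $n$ intervals with $\mu_i(A^+)=\alpha$ for all $i$.
This takes at most $2n$ cuts, and $2n-2$ cuts can be necessary. Their
proof uses repeated halving, and so rests on the Borsuk-Ulam theorem.
Goldberg and Li~\cite{GL22} placed the corresponding search problem in
\PPA. They also showed that for inverse polynomial error it belongs to
the modulo-$p$ class \PPA-$p$ if
$2(p-1)n\lceil p/2\rceil/\lfloor p/2\rfloor$ cuts are allowed, which
for $p=3$ means $8n$ cuts.

\subsection{Our Results}
Valuations are given by explicit step function densities, as
in~\cite{FG19,DFHM22,GL22}. Our main result removes the dependence on
$n$ from the share obtained by Alon and Graur.

\begin{theorem}\label{THM:share}
  There is a deterministic polynomial time algorithm that, given
  $\mu_1,\dots,\mu_n$, computes a division with at most $n$ cuts such
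  that $\mu_i(A^+)\ge 2^{-24}$ and $\mu_i(A^-)\ge 2^{-24}$ for all $i$.
\end{theorem}

Together with~\cite{DFHM22} this determines the approximability of
consensus halving up to a constant factor. Unless all of \PPA\ is
solvable in polynomial time, the supremum of the constant shares that
can be guaranteed efficiently lies strictly between $0$ and $1/2$. We
have not tried to optimize the constant, and we do not determine the
threshold. The theorem extends, with other constants, to arbitrary
atomless measures given by an oracle, to necklaces, and to any fixed
number $k$ of sides with the optimal number $(k-1)n$ of cuts.

Our second result is that with twice as many cuts the Brouwer fixed
point theorem suffices for an exact solution, in any ratio.

\begin{theorem}\label{THM:PPAD}
  The following problem belongs to \PPAD. Given $\mu_1,\dots,\mu_n$ and
  a rational $\alpha\in[0,1]$, find a union $S$ of at most $n$
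  intervals such that $\mu_i(S)=\alpha$ for all $i$.
\end{theorem}

In particular, the \PPA-hardness of consensus halving does not extend
to $2n$ cuts unless $\PPA=\PPAD$. It also follows that necklace
splitting with $k$ thieves and $2(k-1)n$ cuts is in \PPAD. Since \PPAD\
is contained in every class \PPA-$p$~\cite{Hol21}, the theorem implies
both membership results of Goldberg and Li quoted above, with no error
and with $2n$ cuts for all $p$ at once. We do not know whether the
problem in Theorem~\ref{THM:PPAD} is \PPAD-hard, nor whether its
version for algebraic circuits belongs to the class \FIXP\
of~\cite{EY10}.

\subsection{Comparison to previous work}
The algorithm of Alon and Graur reserves disjoint intervals, two for
each agent, and gives the two to different sides. This approach cannot
do better than a share of order $1/n$. To see this, let agent $j<n$ be
concentrated near $j/n$ and let agent $n$ be uniform on $[0,1]$. Any
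interval reserved for agent $n$ then has length $O(1/n)$. We therefore
allow the reserved intervals to overlap, and we require only that the
interference between the agents is acyclic. The agents are ordered by a
peeling procedure modelled on the degeneracy ordering of a graph. The
main step, Proposition~\ref{PROP:pivots}, places one cut for each
peeled agent so that the cuts never accumulate in an interval needed by
an agent that comes later.

The agents that survive the peeling overlap so heavily that discrepancy
methods apply. Here we use known ideas: a walk that keeps tight
constraints fixed, as in the work of Lovett and Meka~\cite{LM15} and
its deterministic version~\cite{LRR17}, the subdivision of fractional
intervals as in~\cite{AG20}, and the rounding of Beck and
Fiala~\cite{BF81}.

The plan of the proof of Theorem~\ref{THM:PPAD} is taken from Kane's
construction of small designs on path connected spaces~\cite{Kan15}.
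Kane rounds the points of a polytope continuously to configurations,
uses the dimension of a face to bound the rounding error on the
boundary, and concludes by a degree argument. We carry this out for
unions of intervals, using a variant of the classical rounding of
cumulative sums. The error estimate has to be sharp here, since the
number of cuts is optimal up to an additive constant.

\subsection{Organization of Paper}
Section~\ref{SEC:prelim} fixes the model and collects the tools that we
use. Section~\ref{SEC:PPAD} studies a polytope of fractional unions of
intervals and proves Theorem~\ref{THM:PPAD}. Section~\ref{SEC:share},
which can be read independently of Section~\ref{SEC:PPAD}, proves
Theorem~\ref{THM:share}.

\section{Preliminaries}\label{SEC:prelim}

\subsection{Divisions and Necklaces}
\begin{definition}
  An \emph{instance} consists of probability measures
  $\mu_1,\dots,\mu_n$ on $[0,1]$ whose densities are step functions,
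  with rational breakpoints and values written in binary. A
  \emph{labeling} is a step function $s\colon[0,1]\to\{-1,1\}$, and its
  \emph{cuts} are the points where it changes sign. It describes the
  division $A^\pm=s^{-1}(\pm1)$.
\end{definition}
We ignore the values of a labeling at individual points. Note that
$\int s\,d\mu_i=\mu_i(A^+)-\mu_i(A^-)$, and that every cut of a product
of two labelings is a cut of one of the factors. We write
$\mu(S)=(\mu_1(S),\dots,\mu_n(S))$.

For Theorem~\ref{THM:share} the restriction to step functions is
inessential. Suppose the measures are atomless and their quantiles are
available from an oracle, as in~\cite{AG20}. Interpolate each
distribution function linearly between the points where it reaches the
multiples of $1/N$. This changes it by at most $1/N$ everywhere, and so
it changes the shares in a division with $n$ cuts by at most $n/N$.
Taking $N=2^{25}n$ gives a share of $2^{-25}$ with $O(n^2)$ queries.

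A \emph{necklace} is a string of beads, of which $m_i\ge1$ have color
$i$, for $i=1,\dots,n$. We turn it into an instance by replacing the
beads by intervals of equal length and letting $\mu_i$ be uniform on
the beads of color $i$. Divisions are mapped back in the usual way.

\begin{observation}\label{OBS:necklace}
  A division of this instance can be changed in polynomial time,
  without increasing the number of cuts, into one that cuts no bead and
  gives the positive side exactly $\floor{m_i\mu_i(A^+)}$ beads of each
  color~$i$.
\end{observation}
\begin{proof}
  A bead that contains both labels may be given entirely to either
  side. This replaces the sequence of labels by a subsequence, so the
  number of cuts does not grow. For each color, give the positive side
  as many of these beads as it needs to reach the stated number.
\end{proof}

\subsection{The Brouwer fixed point theorem and \PPAD}
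We use the following consequence
of~\cite[Proposition~2.2]{EY10}.

\begin{proposition}[Etessami and Yannakakis]\label{PROP:EY}
  Suppose that every instance of size $N$ describes a map $G$ from a
  rational cube to itself. Suppose that $G$ can be evaluated at
  rational points in polynomial time and has Lipschitz constant
  $2^{N^{O(1)}}$. Then the problem of finding a rational $z$ with
  $\norm{G(z)-z}_\infty\le\eps$, where $\eps>0$ is given in binary,
  belongs to \PPAD.
\end{proposition}

We also use that \PPAD\ is closed under polynomial time Turing
reductions~\cite{BJ12}.

\subsection{Tools from Linear Programming and Discrepancy Theory}
Linear programs and convex quadratic programs with rational data can be
solved exactly in polynomial time~\cite{Sch86,KTK80}. We need the
following sensitivity bound~\cite[Theorem~10.5]{Sch86}.

\begin{proposition}\label{PROP:sens}
  Let $B$ be a matrix with $d$ columns, and let $\beta$ bound the
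  absolute values of the entries of the inverses of its nonsingular
  submatrices. If $\min\{\ip cx: Bx\le b\}$ and
  $\min\{\ip cx: Bx\le b'\}$ are both finite, then every optimal
  solution of the first program is within $\ell_\infty$-distance
  $d\beta\norm{b-b'}_\infty$ of an optimal solution of the second.
\end{proposition}

A coordinate of $x\in[-1,1]^m$ is \emph{fractional} if it is not
$\pm1$. The next lemma is the theorem of Beck and Fiala~\cite{BF81} for
matrices with arbitrary entries.

\begin{lemma}[Beck and Fiala]\label{LEM:BF}
  Let $B$ be a rational matrix whose $m$ columns have $\ell_1$-norm at
  most $\gamma>0$, and let $x\in[-1,1]^m$ be rational. In polynomial
  time one can find $z\in\{-1,1\}^m$ that differs from $x$ only in
  fractional coordinates and satisfies
  $\norm{B(z-x)}_\infty\le2\gamma$.
\end{lemma}
\begin{proof}
  Call a row large if its restriction to the currently fractional
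  coordinates has $\ell_1$-norm greater than $\gamma$. As long as there
  are fractional coordinates, they outnumber the large rows. So we can
  move them, keeping the values of the large rows fixed, until one of
  them reaches $\pm1$. After a row has ceased to be large its value
  changes by at most $2\gamma$ in total.
\end{proof}

\begin{lemma}\label{LEM:partial}
  Let $B$ be a rational matrix whose $m$ columns have squared
  $\ell_2$-norm at most $\beta$, where $\beta>0$ is rational, and let
  $\theta>0$ be rational. In polynomial time one can find
  $x\in[-1,1]^m$ with $\norm{Bx}_\infty\le\theta$ and at most
  $4\beta m/\theta^2$ fractional coordinates.
\end{lemma}
\begin{proof}
  Let $Q(x)=2\beta\norm x_2^2-\norm{Bx}_2^2$. Starting from $x=0$ we
  maintain $x\in[-1,1]^m$, $\norm{Bx}_\infty\le\theta$ and $Q(x)\ge0$.
  Let $F$ be the set of fractional coordinates and $T$ the set of rows
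  $i$ with $\abs{(Bx)_i}=\theta$. Then
  $\abs T\theta^2\le\norm{Bx}_2^2\le2\beta m$, so we are done if
  $\abs F\le2\abs T$.

  Otherwise the vectors that are supported on $F$ and orthogonal to the
  rows in $T$ form a space of dimension $d>\abs F/2$. Compute a
  rational orthogonal basis $v_1,\dots,v_d$ of it. Bessel's inequality,
  applied to each row restricted to $F$, gives
  \[
    \sum_{l=1}^d\frac{\norm{Bv_l}_2^2}{\norm{v_l}_2^2}
    \le\sum_i\sum_{j\in F}B_{ij}^2\le\beta\abs F<2\beta d\enspace.
  \]
  Hence some basis vector $v$ has $Q(v)\ge0$. Choose its sign so that
  the linear term of $\lambda\mapsto Q(x+\lambda v)$ is nonnegative.
  Then $Q(x+\lambda v)\ge0$ for all $\lambda\ge0$. We increase
  $\lambda$ until a coordinate leaves $F$ or a row enters $T$. Since
  $F$ only shrinks and $T$ only grows, the number of steps is at most
  the number of rows plus the number of columns.
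\end{proof}

In both proofs the direction of a step is determined, up to sign, by
the input and two index sets, so it has polynomial bitsize. A step
therefore multiplies the common denominator of the current point by an
integer of polynomial bitsize, and all numbers stay polynomially long.

\section{Exact Division with $2n$ Cuts}\label{SEC:PPAD}
In this section we prove Theorem~\ref{THM:PPAD}. Partition $[0,1)$ into
consecutive nonempty half-open intervals $E_1,\dots,E_M$ on which all
densities are constant, and let $V$ be the $n\times M$ matrix with
entries $V_{ie}=\mu_i(E_e)$.

\subsection{Fractional Unions of Intervals}
For $x\in[0,1]^M$ put $x_0=0$ and define the cumulative rise and fall
\[
  U_e(x)=\sum_{j=1}^e\max(x_j-x_{j-1},0)\enspace,\qquad
  D_e(x)=\sum_{j=1}^e\max(x_{j-1}-x_j,0)\enspace.
\]
Both are nondecreasing in $e$, and $U_e(x)-D_e(x)=x_e$. For $k\ge0$ we
define the polytope
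\[
  X_k=\{x\in[0,1]^M\mid U_M(x)\le k\}\enspace.
\]
For a finite union $S$ of intervals let $\chi(S)_e$ be the fraction of
the length of $E_e$ that is covered by $S$. Then $\mu(S)=V\chi(S)$.

\begin{lemma}\label{LEM:cover}
  If $S$ is a union of at most $k$ intervals, then $\chi(S)\in X_k$.
\end{lemma}
\begin{proof}
  We may take the intervals to be disjoint, so that $\chi(S)$ is the
  sum of their vectors. The vector of a single interval first rises and
  then falls, so its total rise is at most~$1$. Finally, $U_M$ is
  subadditive.
\end{proof}

In the other direction we round vectors to sets. Given $x$, put
$U(t)=U_e(x)$ and $D(t)=D_e(x)$ for $t\in E_e$. For a function
$\theta\colon[0,1)\to\RR$ let
\[
  S(x,\theta)=\bigl\{t\in[0,1)\;\big|\;
  \floor{U(t)+\theta(t)}>\floor{D(t)+\theta(t)}\bigr\}\enspace.
\]
Since $0\le U-D\le1$, the difference of the two integer parts is the
indicator function of this set. Adding an integer to $\theta(t)$ does
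not affect whether $t$ belongs to it.

\begin{lemma}\label{LEM:round}
  Let $x\in X_n$, and let $\theta$ be nondecreasing with values in
  $[0,b)$, where $b$ is a positive integer. Then $S(x,\theta)$ is a
  union of at most $n+b-1$ intervals.
\end{lemma}
\begin{proof}
  A point $t$ is in the set if and only if
  $D(t)+\theta(t)<l\le U(t)+\theta(t)$ for some integer $l$, and then
  $1\le l\le n+b-1$. As $D+\theta$ and $U+\theta$ are nondecreasing,
  each value of $l$ contributes one interval, possibly empty.
\end{proof}

\subsection{A Continuous Rounding}
Let $Y=\{Vx\mid x\in X_n\}$, a polytope contained in $[0,1]^n$. For
$y\in Y$ let $\xi(y)$ be the lexicographically smallest $x\in X_n$ with
$Vx=y$. We round it with the function $\mathrm{id}(t)=t$, and define
\[
  S_y=S(\xi(y),\mathrm{id})\enspace,\qquad
  \Phi(y)=\mu(S_y)-(\alpha,\dots,\alpha)\enspace.
\]
By Lemma~\ref{LEM:round} the set $S_y$ is a union of at most $n$
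intervals, so our task is to find a zero of $\Phi$.

\begin{lemma}\label{LEM:lip}
  For rational $y\in Y$, the set $S_y$ and the vector $\Phi(y)$ are
  computable in polynomial time. The map $\Phi$ has Lipschitz constant
  $2^{N^{O(1)}}$, where $N$ is the size of the input.
\end{lemma}
\begin{proof}
  The points $x\in X_n$ with $Vx=y$ are the projections of the
  solutions $(x,v)\in\RR^{2M}$ of
  \[
    0\le x_e\le1,\quad v_e\ge0,\quad v_e\ge x_e-x_{e-1}
    \quad(1\le e\le M),\qquad \sum_e v_e\le n,\qquad Vx=y\enspace.
  \]
  So $\xi(y)$ is found by lexicographic linear programming. On each
  $E_e$ the two integer parts defining $S_y$ jump at most once each, at
  explicit rational points. This proves the first claim.

  Now fix $y,y'\in Y$. If $\rho>0$ is small enough, every solution of
  the system minimizing $\sum_e\rho^ex_e$ has $x=\xi(y)$, and likewise
  for $y'$. Since $y$ occurs only in the right-hand side,
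  Proposition~\ref{PROP:sens} gives
  $\norm{\xi(y)-\xi(y')}_\infty\le2^{N^{O(1)}}\norm{y-y'}_\infty$.
  For real $a,a'$ we have
  $\int_0^1\abs{\floor{a+t}-\floor{a'+t}}\,dt=\abs{a-a'}$. Hence, with
  $x=\xi(y)$ and $x'=\xi(y')$, the symmetric difference of $S_y$ and
  $S_{y'}$ has length at most
  \[
    \sum_{e=1}^M\bigl(\abs{U_e(x)-U_e(x')}+\abs{D_e(x)-D_e(x')}\bigr)
    \le4M^2\norm{x-x'}_\infty\enspace.
  \]
  The densities are bounded by $2^N$, and the second claim follows.
\end{proof}

The central fact is that $\Phi$ never points inwards on the boundary
of~$Y$.

\begin{proposition}\label{PROP:boundary}
  Let $w\in\RR^n$, and let $y$ maximize $\ip wy$ over $Y$. Then
  $\ip w{\Phi(y)}\ge0$.
\end{proposition}
\begin{proof}
  We may assume $w\ne0$. Define
  \[
    g(S)=\ip w{\mu(S)}\enspace,\qquad
    h(k)=\max_{x\in X_k}\ip w{Vx}\enspace.
  \]
  The function $h$ is nondecreasing, and it is concave because $U_M$ is
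  convex. By Lemma~\ref{LEM:cover}, $g(S)\le h(k)$ for every union $S$
  of at most $k$ intervals. Let $x=\xi(y)$, so that $\ip w{Vx}=h(n)$.

  We first decompose $x$. For $c\in[0,1)$ define vectors $u(c)$, $d(c)$
  and $z(c)$ by
  \[
    u_e(c)=\floor{U_e(x)+c}\enspace,\qquad
    d_e(c)=\floor{D_e(x)+c}\enspace,\qquad z(c)=u(c)-d(c)\enspace.
  \]
  The pair $(u(c),d(c))$ is a right-continuous step function of $c$.
  Let $c_1<\dots<c_q$ be its jumps in $(0,1)$, and put $c_0=0$ and
  $c_{q+1}=1$. For $0\le j\le q$ let $z^j=z(c_j)$, and let
  $R_j=S(x,c_j)$ be the rounding by the constant function $c_j$. Then
  $z^j=\chi(R_j)$, which lies in $X_n$ by Lemmas~\ref{LEM:cover}
  and~\ref{LEM:round}. Since $\int_0^1\floor{a+c}\,dc=a$ for real $a$,
  \begin{equation}\label{EQ:decomp}
    x=\sum_{j=0}^q(c_{j+1}-c_j)\,z^j\enspace.
  \end{equation}
  This is a convex combination with positive coefficients, and $x$ is a
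  maximizer. Therefore $g(R_j)=\ip w{Vz^j}=h(n)$ for every~$j$.

  Next we show that $q\le n-1$. Each coordinate of $(u(c),d(c))$ jumps
  at most once in $(0,1)$. The $q$ increments of the pair thus have
  disjoint nonempty supports, so its $q+1$ values are affinely
  independent. Moreover $(u(c),d(c))$ is the image of $z(c)$ under a
  linear map that does not depend on $c$. Indeed, with the convention
  $u_0(c)=z_0(c)=0$,
  \[
    u_e(c)-u_{e-1}(c)=
    \begin{cases}
      z_e(c)-z_{e-1}(c)&\text{if }x_e>x_{e-1},\\
      0&\text{otherwise,}
    \end{cases}
  \]
  because $D_e(x)=D_{e-1}(x)$ in the first case and $U_e(x)=U_{e-1}(x)$
  in the second. Hence $z^0,\dots,z^q$ are affinely independent as
  well. Suppose their images under $V$ were not. Then there would be
  numbers $\lambda_j$ with sum zero such that $v=\sum_j\lambda_jz^j$ is
  nonzero and $Vv=0$. By~\eqref{EQ:decomp}, both $x+\rho v$ and
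  $x-\rho v$ lie in $X_n$ for small $\rho>0$. Both are mapped to $y$,
  and one of them is lexicographically smaller than $x$, a
  contradiction. So $Vz^0,\dots,Vz^q$ are affinely independent points
  of a hyperplane in $\RR^n$, and $q\le n-1$.

  Finally we estimate $g(S_y)$. On $[c_j,c_{j+1})$ the set $S_y$ agrees
  with $R_j$. For $1\le j\le q$ let
  \[
    H_j=\bigl(R_j\cap[0,c_j)\bigr)\cup\bigl(R_{j-1}\cap[c_j,1)\bigr)\enspace.
  \]
  This is the set $S(x,\theta)$ for the function $\theta$ that equals
  $c_j$ on $[0,c_j)$ and $c_{j-1}+1$ on $[c_j,1)$. This function is
  nondecreasing with values in $[0,2)$. By Lemma~\ref{LEM:round}, $H_j$
  is a union of at most $n+1$ intervals, and so $g(H_j)\le h(n+1)$. On
  each interval $[c_l,c_{l+1})$ the sets
  $H_1,\dots,H_l,S_y,H_{l+1},\dots,H_q$ agree with $R_0,\dots,R_q$, in
  this order. Consequently
  \[
    g(S_y)=\sum_{j=0}^qg(R_j)-\sum_{j=1}^qg(H_j)
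    \ge h(n)-q\bigl(h(n+1)-h(n)\bigr)\enspace.
  \]
  Using $q\le n-1$ and then the concavity of $h$, we get
  \[
    g(S_y)\ge h(n)-(n-1)\bigl(h(n+1)-h(n)\bigr)\ge h(1)\enspace.
  \]
  The vector in $\RR^M$ with all coordinates equal to $\alpha$ lies in
  $X_1$, and $V$ maps it to $(\alpha,\dots,\alpha)$. Thus
  $h(1)\ge\ip w{(\alpha,\dots,\alpha)}$, which completes the proof.
\end{proof}

\subsection{Reduction and Correctness}

\paragraph{The Brouwer Function.}
Let $\pi\colon\RR^n\to Y$ be the Euclidean projection. It is
$1$-Lipschitz, and it is computed by minimizing $\norm{Vx-z}_2^2$ over
$x\in X_n$, which is a convex quadratic program of polynomial size.
Define
\[
  G(z)=\pi(z)-\Phi(\pi(z))\enspace.
\]
As $Y\subseteq[0,1]^n$ and $\Phi$ takes values in $[-1,1]^n$, the map
$G$ sends the cube $[-1,2]^n$ to itself. By Lemma~\ref{LEM:lip} it
satisfies the hypotheses of Proposition~\ref{PROP:EY}.

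Suppose that $\norm{G(z)-z}_\infty\le\eps$, and put $y=\pi(z)$ and
$w=z-y$. Since $y$ is the point of $Y$ nearest to $z$, it maximizes
$\ip w\cdot$ over $Y$. Proposition~\ref{PROP:boundary} gives
$\ip w{\Phi(y)}\ge0$, and hence
\[
  \norm{\Phi(y)}_2^2\le\norm{w+\Phi(y)}_2^2=\norm{z-G(z)}_2^2\le n\eps^2\enspace.
\]
So $\abs{\mu_i(S_y)-\alpha}\le\eps\sqrt n$ for every $i$. In particular,
an exact fixed point of $G$ gives an exact solution.

\paragraph{Mapping back a Solution.}
Up to finitely many points, write $S_y$ as
$[b_1,b_2]\cup\dots\cup[b_{2n-1},b_{2n}]$ with
$0\le b_1\le\dots\le b_{2n}\le1$. Now treat the $b_l$ as variables,
keeping their order and confining each to the closure of an interval
$E_e$ that contains its present value. The measures of the resulting
set $S$ are affine functions of the variables, so minimizing
$\max_i\abs{\mu_i(S)-\alpha}$ is a linear program. Its data are
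determined by the input and the $2n$ chosen indices $e$. There is
therefore a polynomial $p$, independent of $\eps$, such that its value
is either $0$ or at least $2^{-p(N)}$. We choose $\eps=2^{-p(N)}/(2n)$.
The value is then $0$, and an optimal solution is an exact division.
This proves Theorem~\ref{THM:PPAD}.\qed

\begin{corollary}
  The following problem belongs to \PPAD. Given $k\ge2$ and a necklace
  with $n$ colors in which every $m_i$ is divisible by $k$, split it
  with at most $2(k-1)n$ cuts so that each of $k$ thieves gets $m_i/k$
  beads of each color~$i$.
\end{corollary}
\begin{proof}
  Apply Theorem~\ref{THM:PPAD} with $\alpha=1/k$, followed by
  Observation~\ref{OBS:necklace}, to serve the first thief with at most
  $2n$ cuts. Concatenate the remaining beads and continue with $k-1$
  thieves. This is a Turing reduction to a problem in \PPAD.
\end{proof}

\section{Approximate Consensus Halving with $n$ Cuts}\label{SEC:share}
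In this section we prove Theorem~\ref{THM:share}. We fix the constants
\[
  L=2^{11}\enspace,\qquad \delta=\frac8L=2^{-8}\enspace,\qquad
  \eta=\frac1{2L^2}=2^{-23}\enspace.
\]

\subsection{Overview of the Algorithm}

\paragraph{Peeling.}
Start with the set $R$ of all agents. While $R$ is nonempty, divide
$[0,1]$ into $\lceil\abs R/2\rceil$ consecutive closed intervals of
equal mass with respect to $\sum_{j\in R}\mu_j$. This mass is between
$1$ and $2$. If some agent $i\in R$ values one of these intervals at
more than $\delta$, call that interval $I_i$, remove $i$ from $R$, and
repeat with a new subdivision. Otherwise stop.

The agents that remain form the \emph{core}, which may be empty.
Renumber the agents so that the core is $\{1,\dots,r\}$ and the others
were removed in the order $n,n-1,\dots,r+1$. Write
$\nu_i=\mu_1+\dots+\mu_i$, with $\nu_0=0$. Then
\begin{equation}\label{EQ:peeled}
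  \mu_i(I_i)>\delta\quad\text{and}\quad\nu_i(I_i)\le2
  \qquad\text{for all }i>r\enspace.
\end{equation}

\paragraph{Cells.}
If $r>0$, the last subdivision consists of $m=\lceil r/2\rceil$
\emph{cells} $C_1,\dots,C_m$ with
\begin{equation}\label{EQ:core}
  1\le\nu_r(C_j)\le2\quad\text{and}\quad\mu_i(C_j)\le\delta
  \qquad\text{for all }i\le r\text{ and }j\le m\enspace.
\end{equation}
Divide every cell into $16$ \emph{subcells} of equal $\nu_r$-mass, and
let $P_r$ be the set of the $16m-1$ points separating consecutive
subcells. If $r=0$, let $P_r$ be empty. The core will make at most $r$
cuts, all of them in~$P_r$.

\paragraph{Zones and Pivots.}
Every agent $i>r$ will be given an interval $Z_i$, its \emph{zone}, and
a point $t_i$ inside it, its \emph{pivot}. The agent may cut only at
its pivot, and it obtains both of its shares inside its zone. Zones may
overlap. However, the interior of $Z_i$ will contain no point of $P_r$
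and no pivot $t_j$ with $j<i$.

\paragraph{Order of Decisions.}
The pivots are placed in the order $r+1,\dots,n$. The agents then
decide whether to use them in the opposite order, and the core decides
last. A cut reverses all labels to its right. Once agent $i$ has
decided, each later cut therefore reverses either all of $Z_i$ or none
of it, and neither does the agent any harm.

\subsection{Construction of Pivots}
To find a zone for agent $i$ we need $I_i$ to contain only a constant
number of the points chosen so far. By~\eqref{EQ:peeled} the earlier
agents have only constant total mass in $I_i$, but this alone does not
prevent many of them from putting their pivots there. We prevent it by
maintaining the following property.

\begin{definition}
  A finite set $P\subseteq[0,1]$ is \emph{sparse} for a measure $\nu$
  if $\abs{P\cap J}\le L(\nu(J)+2)$ for every closed interval
  $J\subseteq[0,1]$.
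\end{definition}

It is enough to check intervals with both endpoints in $P$, so sparsity
can be tested in polynomial time.

\begin{proposition}\label{PROP:pivots}
  In polynomial time one can find, for $i=r+1,\dots,n$, an interval
  $Z_i=[a_i,b_i]$ and a point $t_i\in(a_i,b_i)$ such that the following
  hold, where $P_i=P_{i-1}\cup\{t_i\}$.
  \begin{enumerate}
  \item[(i)] $\mu_i([a_i,t_i])=\mu_i([t_i,b_i])=\eta$.
  \item[(ii)] The interior of $Z_i$ contains no point of $P_{i-1}$.
  \item[(iii)] $P_i$ is sparse for $\nu_i$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  Consecutive points of $P_r$ are separated by $\nu_r$-mass at least
  $1/16$. Thus $\abs{P_r\cap J}\le16\nu_r(J)+1$ for every interval $J$,
  and $P_r$ is sparse for $\nu_r$. Now let $i>r$, and suppose that
  $P=P_{i-1}$ is sparse for $\nu_{i-1}$. By~\eqref{EQ:peeled} we have
  $\nu_{i-1}(I_i)<2$, and so
  \begin{equation}\label{EQ:few}
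    \abs{P\cap I_i}\le4L-1\enspace.
  \end{equation}

  Since $\mu_i(I_i)>8/L$, we can mark off $8L$ consecutive intervals
  from the left end of $I_i$, each of $\mu_i$-mass $1/L^2=2\eta$. Call
  one of them \emph{free} if its interior avoids $P$.
  By~\eqref{EQ:few}, at least $4L+1$ of them are free. Let $Z$ be free
  interval number $L+1$ from the left, and let $Z'$ be free interval
  number $3L+1$. Let $t\in Z$ and $t'\in Z'$ divide their $\mu_i$-mass
  in half. Both $(Z,t)$ and $(Z',t')$ satisfy (i) and~(ii). Counting
  the intervals on either side and in between, we get
  \begin{equation}\label{EQ:apart}
    \mu_i(I_i\cap[0,t])\ge\frac1L\enspace,\qquad
    \mu_i([t,t'])\ge\frac2L\enspace,\qquad
    \mu_i(I_i\cap[t',1])\ge\frac1L\enspace.
  \end{equation}

  We claim that one of the two choices also satisfies~(iii). Suppose
  that $P\cup\{t\}$ is not sparse for $\nu_i$, and let $J$ be an
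  interval witnessing this. Since $P$ is sparse for
  $\nu_{i-1}\le\nu_i$, the interval $J$ contains $t$, and
  \[
    L(\nu_i(J)+2)-1<\abs{P\cap J}\le L(\nu_{i-1}(J)+2)\enspace.
  \]
  Comparing the outer terms gives $\mu_i(J)<1/L$. The first inequality
  gives $\abs{P\cap J}\ge2L$, as this number is an integer. If
  $P\cup\{t'\}$ also fails to be sparse, we get an interval $J'\ni t'$
  with the same two properties. By~\eqref{EQ:apart}, the intervals $J$
  and $J'$ are disjoint and both lie inside $I_i$. Then
  $\abs{P\cap I_i}\ge4L$, contradicting~\eqref{EQ:few}.

  The algorithm tests both choices and keeps one that is sparse. The
  candidate points for agent $i$ are quantiles of $\mu_i$ measured from
  the left end of $I_i$, which is itself a quantile of $\nu_i$. They
  therefore have polynomial bitsize.
\end{proof}

\begin{lemma}\label{LEM:sigma}
  In polynomial time one can find a labeling $\sigma$ with at most
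  $n-r$ cuts that has the following property. For every labeling $\tau$
  whose cuts lie in $P_r$, the labeling $\sigma\tau$ gives both sides a
  share of at least $\eta/2$ of $\mu_i$, for every $i>r$.
\end{lemma}
\begin{proof}
  Start with the constant labeling $\sigma=1$. For $i=n,n-1,\dots,r+1$
  compute
  \[
    u=\int_{a_i}^{t_i}\sigma\,d\mu_i\enspace,\qquad
    v=\int_{t_i}^{b_i}\sigma\,d\mu_i\enspace,
  \]
  and reverse the sign of $\sigma$ on $(t_i,1]$ if $uv>0$. This adds at
  most one cut. Afterwards the two integrals lie in $[-\eta,\eta]$ and
  their product is at most $0$, so
  \begin{equation}\label{EQ:zone}
    \abs{\int_{Z_i}\sigma\,d\mu_i}\le\eta\enspace.
  \end{equation}
  The later steps, and the multiplication by $\tau$, multiply $\sigma$
  by a labeling whose cuts lie in $P_{i-1}$. By
  Proposition~\ref{PROP:pivots}(ii) such a labeling is constant on the
  interior of $Z_i$. Hence~\eqref{EQ:zone} also holds for the final
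  labeling $\sigma\tau$. As $\mu_i(Z_i)=2\eta$, each side receives at
  least $(2\eta-\eta)/2$ of $\mu_i$ inside~$Z_i$.
\end{proof}

\subsection{Balancing the Core}
The core has to cope with the labeling $\sigma$, which may have many
more than $r$ cuts. It spends about half of its own cuts on the
boundaries between cells. The other half is used to subdivide the few
cells that a partial coloring leaves fractional.

\begin{lemma}\label{LEM:tau}
  Suppose $r>0$. Given any labeling $\sigma$ with rational cuts, one
  can find in polynomial time a labeling $\tau$ with at most $r$ cuts,
  all in $P_r$, such that $\abs{\int\sigma\tau\,d\mu_i}\le19/20$ for
  every $i\le r$.
\end{lemma}
\begin{proof}
  Let $B$ be the $r\times m$ matrix with
  $B_{ij}=\int_{C_j}\sigma\,d\mu_i$. By~\eqref{EQ:core} each column has
  $\ell_1$-norm at most $2$ and $\ell_\infty$-norm at most $\delta$, so
  its squared $\ell_2$-norm is at most $2\delta=1/128$.
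  Lemma~\ref{LEM:partial} with $\beta=1/128$ and $\theta=7/10$ gives
  $x\in[-1,1]^m$ with $\norm{Bx}_\infty\le7/10$. The number $f$ of its
  fractional coordinates satisfies
  \[
    f\le\frac{4m}{128\cdot(7/10)^2}=\frac{25m}{392}<\frac m{15}\enspace.
  \]

  Now pass to subcells. Let $B'$ be the matrix with one column for each
  subcell $C$, with entries $\int_C\sigma\,d\mu_i$ for $i\le r$. Its
  columns have $\ell_1$-norm at most $2/16=1/8$. Let $x'$ assign the
  value $x_j$ to every subcell of $C_j$, so that $B'x'=Bx$.
  Lemma~\ref{LEM:BF} rounds $x'$ to a sign vector $z$ with
  \[
    \norm{B'z}_\infty\le\frac7{10}+\frac28=\frac{19}{20}\enspace.
  \]
  Let $\tau$ label each subcell by its coordinate of $z$. Then the cuts
  of $\tau$ lie in $P_r$, and $\int\sigma\tau\,d\mu_i=(B'z)_i$.

  It remains to count the cuts. The rounding changes only fractional
  coordinates, so $\tau$ is constant on every cell $C_j$ with
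  $x_j=\pm1$. There are at most $m-1$ cuts between cells, and at most
  $15$ inside each of the other $f$ cells. The total is at most
  $m-1+15f\le2m-1\le r$.
\end{proof}

\subsection{Algorithm and Correctness}
The algorithm peels the agents, which takes at most $n$ rounds, and
places the pivots by Proposition~\ref{PROP:pivots}. It computes
$\sigma$ by Lemma~\ref{LEM:sigma} and then $\tau$ by
Lemma~\ref{LEM:tau}, taking $\tau=1$ if $r=0$. The output is the
labeling $\sigma\tau$. All steps are deterministic and run in
polynomial time.

The output has at most $(n-r)+r=n$ cuts. For $i>r$ both sides receive
at least $\eta/2=2^{-24}$ of $\mu_i$ by Lemma~\ref{LEM:sigma}. For
$i\le r$ both sides receive at least $(1-19/20)/2=1/40$ by
Lemma~\ref{LEM:tau}. This proves Theorem~\ref{THM:share}.\qed

\subsection{Necklaces and More Sides}

\begin{corollary}
  \textup{(i)} A necklace with $n$ colors can be split in polynomial
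  time with at most $n$ cuts so that each of two thieves gets at least
  $\floor{2^{-24}m_i}$ beads of each color $i$.
  \textup{(ii)} For every fixed $k\ge2$, an instance with $n$ measures
  can be divided in polynomial time among $k$ sides, with at most
  $(k-1)n$ cuts, so that every side receives at least $(2k)^{-24}$ of
  every measure.
\end{corollary}
\begin{proof}
  Part~(i) follows from Theorem~\ref{THM:share} and
  Observation~\ref{OBS:necklace}. For part~(ii), apply
  Theorem~\ref{THM:share} and assign $\lceil k/2\rceil$ sides to $A^+$
  and $\lfloor k/2\rfloor$ sides to $A^-$. In each of the two sets,
  concatenate the pieces into one interval, normalize the measures, and
  recurse. The theorem is applied $k-1$ times, and each application
  adds at most $n$ cuts. The depth of the recursion is
  $\lceil\log_2k\rceil$, so every share is at least
  $2^{-24\lceil\log_2k\rceil}\ge(2k)^{-24}$.
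\end{proof}

\begin{thebibliography}{DFHM22}
\small

\bibitem[ABB20]{ABB20} J.~Aisenberg, M.~L.~Bonet, and S.~Buss.
  2-D Tucker is PPA complete. \emph{J. Comput. Syst. Sci.} 108, 2020.

\bibitem[AG20]{AG20} N.~Alon and A.~Graur. Efficient splitting of
  measures and necklaces. arXiv:2006.16613, 2020.

\bibitem[Alo87]{Alo87} N.~Alon. Splitting necklaces.
  \emph{Adv. Math.} 63, 1987.

\bibitem[BF81]{BF81} J.~Beck and T.~Fiala. ``Integer-making''
  theorems. \emph{Discrete Appl. Math.} 3, 1981.

\bibitem[BHH21]{BHH21} E.~Batziou, K.~A.~Hansen, and K.~H{\o}gh.
  Strong approximate consensus halving and the Borsuk-Ulam theorem.
  In \emph{ICALP}, 2021.

\bibitem[BJ12]{BJ12} S.~R.~Buss and A.~S.~Johnson. Propositional
  proofs and reductions between NP search problems.
  \emph{Ann. Pure Appl. Logic} 163, 2012.

\bibitem[DFHM22]{DFHM22} A.~Deligkas, J.~Fearnley, A.~Hollender, and
  T.~Melissourgos. Constant inapproximability for PPA. In \emph{STOC},
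  2022. arXiv:2201.10011.

\bibitem[EY10]{EY10} K.~Etessami and M.~Yannakakis. On the complexity
  of Nash equilibria and other fixed points.
  \emph{SIAM J. Comput.} 39, 2010.

\bibitem[FG18]{FG18} A.~Filos-Ratsikas and P.~W.~Goldberg. Consensus
  halving is PPA-complete. In \emph{STOC}, 2018.

\bibitem[FG19]{FG19} A.~Filos-Ratsikas and P.~W.~Goldberg. The
  complexity of splitting necklaces and bisecting ham sandwiches.
  In \emph{STOC}, 2019.

\bibitem[FHSZ20]{FHSZ20} A.~Filos-Ratsikas, A.~Hollender, K.~Sotiraki,
  and M.~Zampetakis. Consensus-halving: Does it ever get easier?
  In \emph{EC}, 2020.

\bibitem[GL22]{GL22} P.~W.~Goldberg and J.~Li. Consensus division in
  an arbitrary ratio. arXiv:2202.06949, 2022.

\bibitem[Hol21]{Hol21} A.~Hollender. The classes PPA-$k$: Existence
  from arguments modulo $k$. \emph{Theoret. Comput. Sci.} 885, 2021.

\bibitem[HR65]{HR65} C.~R.~Hobby and J.~R.~Rice. A moment problem in
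  $L_1$ approximation. \emph{Proc. Amer. Math. Soc.} 16, 1965.

\bibitem[Kan15]{Kan15} D.~M.~Kane. Small designs for path-connected
  spaces and path-connected homogeneous spaces.
  \emph{Trans. Amer. Math. Soc.} 367, 2015.

\bibitem[KTK80]{KTK80} M.~K.~Kozlov, S.~P.~Tarasov, and
  L.~G.~Khachiyan. The polynomial solvability of convex quadratic
  programming. \emph{USSR Comput. Math. Math. Phys.} 20, 1980.

\bibitem[LM15]{LM15} S.~Lovett and R.~Meka. Constructive discrepancy
  minimization by walking on the edges. \emph{SIAM J. Comput.} 44, 2015.

\bibitem[LRR17]{LRR17} A.~Levy, H.~Ramadas, and T.~Rothvoss.
  Deterministic discrepancy minimization via the multiplicative weight
  update method. In \emph{IPCO}, 2017.

\bibitem[Pap94]{Pap94} C.~H.~Papadimitriou. On the complexity of the
  parity argument and other inefficient proofs of existence.
  \emph{J. Comput. Syst. Sci.} 48, 1994.

\bibitem[Sch86]{Sch86} A.~Schrijver. \emph{Theory of Linear and
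  Integer Programming}. Wiley, 1986.

\bibitem[SS03]{SS03} F.~W.~Simmons and F.~E.~Su. Consensus-halving via
  theorems of Borsuk-Ulam and Tucker. \emph{Math. Social Sci.} 45, 2003.

\bibitem[SW85]{SW85} W.~Stromquist and D.~R.~Woodall. Sets on which
  several measures agree. \emph{J. Math. Anal. Appl.} 108, 1985.

\end{thebibliography}

\end{document}
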